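\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\BR}{\mathbf{R}}
\newcommand{\BZ}{\mathbf{Z}}
\newcommand{\BC}{\mathbf{C}}
\newcommand{\BQ}{\mathbf{Q}}
\newcommand{\BF}{\mathbf{F}}
\newcommand{\BA}{\mathbf{A}}
\newcommand{\Av}{\BA_f^v}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\dom}{\backslash}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
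\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\nrd}{nrd}

\title[Limit Multiplicity and Ramanujan Complexes]{Limit Multiplicity for Orthogonal Groups and the Finiteness of Ramanujan Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the multiplicity of a family of non-tempered representations of the split $p$-adic group $SO_{2m+1}$, for $m\geq 2$ and $m\neq 3$, tends to infinity along every sequence of pairwise non-conjugate lattices. It follows that the building of this group has only finitely many Ramanujan quotients. This settles in the negative the problem of constructing a family of Ramanujan complexes for $SO_5$. For $m\geq 26$ there is no Ramanujan quotient at all. For $m\geq4$ we also find the sharp bound which replaces the Ramanujan bound for congruence quotients; only the upper half of this last result uses the endoscopic classification.
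\end{abstract}

\maketitle

\tableofcontents

\section{Introduction.}

Let $G$ be a simple group over a $p$-adic field $k$, and let $\Gamma\subset G$ be a lattice. The quotient by $\Gamma$ of the Bruhat--Tits building of $G$ is a finite complex, or an orbi-complex if $\Gamma$ has torsion. Its spectrum is governed by the irreducible constituents of $L^2(\Gamma\dom G)$ which have an Iwahori-fixed vector. The quotient and the lattice are called \emph{Ramanujan} if each of these constituents is tempered or one-dimensional. For $G=PGL_2(k)$ this is the notion of Ramanujan graph of Lubotzky--Phillips--Sarnak \cite{LPS}.

Infinite families of Ramanujan complexes were built for $PGL_n$ over local function fields by Li \cite{Li} and Lubotzky--Samuels--Vishne \cite{LSV}. In characteristic zero they have been obtained from unitary groups, in three variables in \cite{EP,EFMP} and in higher rank in \cite{DMZ}. All of these groups have absolute type $A$. Evra, Gerbelli-Gauthier and Gustafsson \cite[\S1.3]{EGG} record that no family is known for other types, and single out the first case.

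\begin{question}\label{question}
Is there an infinite family of Ramanujan complexes for $SO_5(k)\simeq PGSp_4(k)$? More generally, is there one for the split group $SO_{2m+1}(k)$, $m\geq2$?
\end{question}

Some lattices are known to fail. The naive Ramanujan conjecture is false for $SO_5$ \cite{HPS}, and this is used in \cite{EGG} to produce non-Ramanujan congruence complexes. The method of Burger--Li--Sarnak \cite{BLS} shows that non-tempered representations appear deep enough in a principal congruence tower. These facts leave room for a careful choice of lattices. Indeed the naive Ramanujan conjecture also fails for $U_3$, and the families of \cite{EP,EFMP} come from choosing the level so as to avoid the counterexamples. For $SO_5$ one is free to vary the number field, the inner form and the level subgroup.

\subsection{Main Theorem}
We show that no such choice succeeds. Let $k$ be a finite extension of $\BQ_p$ with residue field of size $q$, and let $G=SO_{2m+1}(k)$ be split, with $m\geq2$. Write $\nu(r)$ for the irreducible representation of $SL_2(\BC)$ of dimension $r$. We call a spherical representation of $G$ \emph{exceptional} if it is infinite-dimensional and its Satake parameter in $Sp_{2m}(\BC)$ is
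\begin{equation}\label{tz}
t_z=\diag(z,z^{-1})\oplus\nu(2m-2)\big(\diag(q^{1/2},q^{-1/2})\big)
\end{equation}
for some $z\in\BC^\times$. These representations are not tempered. They include the unramified components of Arthur parameters whose restriction to $SL_2(\BC)$ is $\nu(2m-2)\oplus\nu(1)^2$. Let $\ex(\Gamma)$ be their total multiplicity in $L^2(\Gamma\dom G)$.

\begin{theorem}\label{main}
Let $M\geq0$.
\begin{itemize}
\item[(i)] Up to conjugacy, the lattices $\Gamma\subset G$ with $\ex(\Gamma)\leq M$ lie in finitely many commensurability classes.
\item[(ii)] If $m\neq3$, they lie in finitely many conjugacy classes.
\item[(iii)] If $m\geq26$, then $\ex(\Gamma)\geq1$ for every lattice $\Gamma\subset G$.
\end{itemize}
\end{theorem}

A Ramanujan lattice has $\ex(\Gamma)=0$. This answers Question \ref{question} for every $k$ and every $m\neq3$.

\begin{corollary}
For $m\geq2$, $m\neq3$, the group $SO_{2m+1}(k)$ has only finitely many conjugacy classes of Ramanujan lattices. For $m\geq26$ it has none.
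\end{corollary}

One may then ask for the best spectral gap that an infinite family can have. Let $K_0\subset G$ be hyperspecial and let $T$ be Kneser's neighbor operator on $\Gamma\dom G/K_0$. It has degree $1+q+\dots+q^{2m-1}$, and its tempered eigenvalues are at most $2mq^{m-1/2}$. Let $\lambda(\Gamma)$ be its largest eigenvalue on the orthogonal complement of the constants, and put
\[ \lambda_\infty=2q^{m-1/2}+(q+q^2+\dots+q^{2m-2})>2mq^{m-1/2}. \]
Congruence lattices are defined in \S\ref{arithmetic}; they include all maximal lattices.

\begin{theorem}\label{gap}
\begin{itemize}
\item[(i)] Let $m\neq3$. Then $\liminf\lambda(\Gamma_i)\geq\lambda_\infty$ for every sequence of pairwise non-conjugate lattices $\Gamma_i\subset G$.
\item[(ii)] Let $m\geq4$, and assume the endoscopic classification as in \S\ref{conditionality}. Then $\lambda(\Gamma)\leq\lambda_\infty$ for every congruence lattice $\Gamma$.
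\end{itemize}
\end{theorem}

Thus for $m\geq4$, every infinite family of congruence quotients has the same limiting spectral gap.

\subsubsection{Outline of the Proof}
Gerbelli-Gauthier \cite{GG} bounds multiplicities on unitary groups for parameters with Arthur $SL_2$ of the form $\nu(2k)\oplus\nu(1)^{N-2k}$. That work rests on two ideas. First, the Arthur $SL_2$ can be read at any one place, and then constrains all the others. Second, against a nonnegative test function, the contribution of such parameters is controlled by one term without signs, whose size is given by a volume for a smaller group.

We consider the same shape of parameter, but prove lower bounds. In \cite{GG} the term without signs comes from the stabilized trace formula, where the other terms might cancel it. We use Siegel's formula, with $SO_{2m}$ as the smaller group. The steps are as follows.
\begin{enumerate}
\item[(i)] (\S\ref{spheres}) Show that the spheres $SO_{2m+1}(k)/SO_{2m}(k)$ only support the parameters \eqref{tz}. So the shape is detected at the one place $k$.
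\item[(ii)] (\S\ref{positivity}) Count points of discrete $\Gamma$-orbits on spheres. The counting functions take values in $\BZ_{\geq0}$, so they are not constant if their mean is less than $1$. This bounds $\ex(\Gamma)$ below in terms of the infimum $\rho(\Gamma)$ of the means.
\item[(iii)] (\S\ref{siegel}) Write the means as adelic volumes.
\item[(iv)] (\S\S\ref{levels}--\ref{maximal}) Show that a lower bound on $\rho(\Gamma)$ leaves finitely many number fields, quadratic spaces and maximal lattices.
\item[(v)] (\S\ref{subgroups}) Show that it also bounds the index of $\Gamma$ in a maximal lattice. Otherwise a proper subgroup of $SO_{2m+1}$ would be transitive on the sphere, which forces $m=3$.
\item[(vi)] (\S\ref{applications}) Deduce Theorem \ref{gap}. Part (ii) uses the first idea of \cite{GG} in its original form: the archimedean places restrict the Arthur $SL_2$, and the restriction carries over to $k$.
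\end{enumerate}

\begin{remark}
For $m=3$ we do not decide whether a single commensurability class can contain infinitely many Ramanujan lattices. The obstacle is the subgroup $G_2\subset SO_7$. We also prove nothing here about non-split groups, or about types $C_m$ and $D_m$ with $m\geq3$.
\end{remark}

The use of a large subgroup to force non-tempered spectrum is due to Burger--Li--Sarnak \cite{BLS}, and step (i) is a case of Rallis' description of the unramified theta correspondence \cite{Ra}. Step (iv) is in the spirit of the finiteness theorems of Borel--Prasad \cite{BP}. Chenevier \cite{Ch} used Arthur parameters to bound eigenvalues of neighbor operators, much as we do in \S\ref{upper}. The new point is uniformity over all lattices, which is what Question \ref{question} requires.

\subsection{Conditionality}\label{conditionality}
Theorem \ref{main}, its corollary and Theorem \ref{gap}(i) are unconditional. Theorem \ref{gap}(ii) uses Arthur's classification \cite{A,AGIKMS} and the transfer from inner forms \cite{Sh}. These rely on the twisted weighted fundamental lemma, for which a proof has been given in the preprint \cite{HD}.

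\section{Parameters, Spheres, and Arithmetic Lattices}

\subsection{Notation}
Let $\mO$ be the ring of integers of $k$ and $\varpi$ a uniformizer. Put $n=2m+1$. Let $W$ have basis $e_0,e_1,\dots,e_m,f_1,\dots,f_m$ and quadratic form
\[ Q\Big(te_0+\sum x_ie_i+\sum y_if_i\Big)=t^2+\sum x_iy_i . \]
We write $(x,y)=Q(x+y)-Q(x)-Q(y)$. Let $L_0$ be the $\mO$-span of the basis, $G=SO(W)$ and $K_0=SO(L_0)$. The norm $\|x\|=\max_{y\in L_0}|(x,y)|$ is $K_0$-invariant. Lattices in $G$ are cocompact, hence finitely generated. We give $\Gamma\dom G$ the invariant probability measure.

\subsection{The Hecke Algebra}
Let $\mH=\mH(G,K_0)$. Every double coset is stable under inversion, so the double cosets act on unitary representations by commuting self-adjoint operators. Let $\delta\in G$ multiply $e_1$ by $\varpi$ and $f_1$ by $\varpi^{-1}$, and fix the other basis vectors. Then $T$ is the characteristic function of $K_0\delta K_0$. By the Cartan decomposition, $K_0$ and $\delta$ generate $G$.

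The coweight of $\delta$ is minuscule, so $T$ acts on a spherical representation with Satake parameter $t$ by $q^{m-1/2}\tr t$. Let $\chi_z$ be the character of $\mH$ attached to $t_z$. Thus
\begin{equation}\label{chizT}
\chi_z(T)=q^{m-1/2}(z+z^{-1})+(q+\dots+q^{2m-2}).
\end{equation}
There are two finite-dimensional spherical representations of $G$: the trivial one, and an unramified quadratic character of the spinor norm. The Satake parameter of the second has only negative eigenvalues, so it is not of the form $t_z$. Hence the eigenspaces for the characters $\chi_z$ in $L^2(\Gamma\dom G/K_0)$ have total dimension $\ex(\Gamma)+1$.

\subsection{Spheres}\label{spheres}
For $\mu\in k$ let $S_\mu=\{x\in W: x\neq0,\ Q(x)=\mu\}$. We call $\{x\in S_\mu:\|x\|=q^j\}$ its $j$-th \emph{shell}. For $\mu\neq0$ the shells with $j\ll0$ are empty, and we fix a $G$-invariant measure on the homogeneous space $S_\mu$.

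\begin{lemma}\label{shells}
A nonempty shell is a single $K_0$-orbit. The $j$-th shell is represented by $\varpi^{-j}(e_1+yf_1+te_0)$ with $y,2t\in\mO$. If $\varpi^{2j}\mu\in\mO$, it is nonempty and we can take $t=0$.
\end{lemma}
\begin{proof}
By scaling we may take $j=0$. For $e\in\{e_1,f_1\}$ and $u\in L_0$ orthogonal to $e_1$ and $f_1$, the Eichler transformation
\[ E_{e,u}(x)=x+(x,e)u-(x,u)e-Q(u)(x,e)e \]
lies in $K_0$. Let $\|x\|=1$, so that the coordinates $x_i,y_i,2t$ are integral and one is a unit. If no $x_i$ or $y_i$ is a unit, then $E_{e_1,e_0}$ makes $x_1$ a unit. Using monomial matrices in $K_0$ we can therefore assume that $x_1=1$.

Now $E_{f_1,u}$ adds $u$ to the component of $x$ orthogonal to $e_1,f_1$. This brings $x$ to the stated form, and allows us to change $t$ by any element of $\mO$. We can also change the sign of $t$, by swapping $e_2$ and $f_2$ at the same time. Finally $\mu=y+t^2$. If $t^2\equiv t'^2 \pmod{\mO}$, then $t-t'$ or $t+t'$ is in $\mO$. So $\mu$ determines the orbit. The last claim is clear.
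\end{proof}

We can thus view a $K_0$-invariant function $\phi$ on $S_\mu$ as a sequence $\phi(j)$. On the cone $S_0$ the action of $h\in\mH$ commutes with scaling, so it has the form
\begin{equation}\label{shift}
(h\phi)(j)=\sum_i c_i(h)\phi(j+i)
\end{equation}
with finitely many nonzero $c_i(h)$. Put $c_h(X)=\sum_i c_i(h)X^i$.

For $\zeta\in\BC^\times$, the function $\phi(j)=\zeta^j$ on $S_0$ is the spherical vector of a representation induced from an unramified character of the Levi subgroup $GL_1\times SO_{n-2}$ which is trivial on $SO_{n-2}$. Therefore $c_h(\zeta)=\chi_z(h)$, where $z$ is a fixed constant multiple of $\zeta$. By \eqref{chizT}, the only nonzero coefficients of $c_T$ satisfy
\begin{equation}\label{jacobi}
c_0(T)=q+\dots+q^{2m-2},\qquad c_1(T)c_{-1}(T)=q^{2m-1}.
\end{equation}

Formula \eqref{shift} also holds on $S_\mu$ once $j$ is large in terms of $h$ and $\mu$. Indeed, the $j$-th shell contains $\varpi^{-j}(e_1+\varpi^{2j}\mu f_1)$. For large $j$ we have $\|g^{-1}(e_1+\varpi^{2j}\mu f_1)\|=\|g^{-1}e_1\|$ for all $g$ in the support of $h$.

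\begin{proposition}\label{local}
Let $\mu\neq0$. If a nonzero $K_0$-invariant function $\phi$ on $S_\mu$ is an eigenfunction of $\mH$, then its character is $\chi_z$ for some $z$.
\end{proposition}
\begin{proof}
Let $\chi$ be the character. The elements $\delta^{\pm1}$ change norms by a factor of at most $q$, and $\delta^{-1}$ moves the representative of Lemma \ref{shells} from the $j$-th shell to the $(j+1)$-st. So if the $j$-th shell is nonempty, then $(T\phi)(j+1)$ is a combination of $\phi(j),\phi(j+1),\phi(j+2)$ in which $\phi(j)$ has a positive coefficient. Hence $\phi(j+1)=\phi(j+2)=0$ implies $\phi(j)=0$, and the germ of $\phi$ at $j=+\infty$ is nonzero.

Germs of sequences form a module over $\BC[X^{\pm1}]$, with $X$ acting as the shift. The annihilator of the germ of $\phi$ is a proper ideal, so it lies in some maximal ideal $(X-\zeta)$. By \eqref{shift} it contains $c_h(X)-\chi(h)$ for every $h$. Thus $\chi(h)=c_h(\zeta)=\chi_z(h)$.
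\end{proof}

\subsection{Arithmetic Lattices}\label{arithmetic}
Let $\Gamma\subset G$ be a lattice. Since $m\geq2$, Margulis' arithmeticity theorem \cite[IX.1.11]{Ma} applies. As $G$ is adjoint and all forms of $SO_n$ come from quadratic spaces, it gives:
\begin{itemize}
\item[-] a totally real field $F$ and a finite place $v$ with $F_v\simeq k$,
\item[-] a totally positive definite quadratic space $(V,Q)$ over $F$ with $V_v\simeq W$,
\end{itemize}
such that $\Gamma\subset SO(V)(F)$ and $\Gamma$ is commensurable with the $v$-integral points. Here we have rescaled $Q$ as needed.

Let $d$ and $D_F$ be the degree and discriminant of $F$. For a finite place $w$, write $\mO_w$, $\BF_w$ and $q_w$ for the ring of integers, the residue field and its size. Let $\Av$ be the ring of finite ad\`eles away from $v$. For a compact open $K\subset SO(V)(\Av)$, put $\Gamma_K=SO(V)(F)\cap K$. Then $\Gamma$ has finite index in some $\Gamma_K$. We call $\Gamma$ a \emph{congruence lattice} if it contains some $\Gamma_K$.

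We will use two properties of the simply connected cover $\Spin(V)$. It has strong approximation with respect to $v$. Moreover its congruence kernel for the set $\{v\}\cup\{w\mid\infty\}$ is finite, since $n\geq5$ and the rank at $v$ is at least $2$. The latter is due to Kneser, Rapinchuk and Tomanov; see \cite{Kn,To} and the survey \cite{PR}.

\section{Lower Bounds from Positivity}

\subsection{Counting Functions}\label{positivity}
Let $\mu\neq0$, and let $\Omega\subset S_\mu$ be nonempty, closed, discrete and $\Gamma$-stable. For $\phi\in C_c^\infty(S_\mu)$ put
\[ \Theta_\Omega\phi(g)=\sum_{y\in\Omega}\phi(g^{-1}y),\qquad g\in\Gamma\dom G. \]
The map $\Theta_\Omega$ is $G$-equivariant. By uniqueness of the invariant measure, there is $c(\Omega)>0$ with
\[ \int_{\Gamma\dom G}\Theta_\Omega\phi=c(\Omega)\int_{S_\mu}\phi . \]
The constant $c(\Omega)$ does not change if $\Gamma$ is replaced by a subgroup of finite index.

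\begin{definition}
Let $\rho(\Gamma)=\inf c(\Omega)\vol(B)$. The infimum is over all $\mu$ and $\Omega$ as above, and all nonempty compact $K_0$-stable sets $B\subset S_\mu$.
\end{definition}

If $\Gamma'\subset\Gamma$ has finite index, then by taking the union of the $\Gamma$-translates of a $\Gamma'$-stable set we find
\begin{equation}\label{index}
\rho(\Gamma)\leq[\Gamma:\Gamma']\,\rho(\Gamma').
\end{equation}

\begin{theorem}\label{lower}
Let $i\geq0$. If $\rho(\Gamma)<(1+\deg T)^{-i}$, then $\ex(\Gamma)\geq i+1$.
\end{theorem}
\begin{proof}
Choose $\Omega$ and $B$ with $c(\Omega)\vol(B)<(1+\deg T)^{-i}$. Let $E$ be the image of $C_c^\infty(S_\mu)^{K_0}$ under $\Theta_\Omega$. It is an $\mH$-submodule of $L^2(\Gamma\dom G/K_0)$, so it has a basis of eigenfunctions. For such an eigenfunction $f$, the functional $\phi\mapsto\ip{\Theta_\Omega\phi}{f}$ is nonzero. It is given by a $K_0$-invariant eigenfunction on $S_\mu$ with the same character as $f$. By Proposition \ref{local}, we get $\dim E\leq\ex(\Gamma)+1$.

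Put $B_0=B$ and $B_{l+1}=B_l\cup K_0\delta K_0B_l$. Then $\vol(B_{l+1})\leq(1+\deg T)\vol(B_l)$. Let $N_l=\Theta_\Omega1_{B_l}\in E$, and let $A_l\neq\emptyset$ be its support. For $l\leq i$ the function $N_l$ has values in $\BZ_{\geq0}$ and mean less than $1$, so $A_l\neq\Gamma\dom G$. On the other hand $A_{l+1}=A_l\cup A_lK_0\delta K_0$, and $K_0$ and $\delta$ generate $G$. Hence
\[ A_0\subsetneq A_1\subsetneq\dots\subsetneq A_{i+1}. \]
The functions $N_0,\dots,N_{i+1}$ are thus linearly independent, and $\dim E\geq i+2$.
\end{proof}

\subsection{Siegel's Formula}\label{siegel}
Let $F,v,V$ be attached to $\Gamma$ as in \S\ref{arithmetic}. For $\mu\in F$ totally positive, let $\mathbf S_\mu$ be the quadric $Q=\mu$ in $V$. It has a rational point by Hasse--Minkowski. We give $\mathbf S_\mu(\BA_F)$ the Tamagawa measure $D_F^{-(n-1)/2}\prod_w|dx/dQ|_w$.

\begin{proposition}\label{prop siegel}
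Let $C\subset\mathbf S_\mu(\Av)$ be nonempty, compact, open and $\Gamma$-stable. Let $B\subset\mathbf S_\mu(F_v)$ be nonempty, compact and $K_0$-stable. Then
\[ \rho(\Gamma)\leq\vol\big(\mathbf S_\mu(F_\infty)\times B\times C\big). \]
\end{proposition}
\begin{proof}
The set $\Omega=\mathbf S_\mu(F)\cap C$ is closed and discrete in $\mathbf S_\mu(F_v)$, because $\mathbf S_\mu(F_\infty)$ is compact. The group $\Spin(V)$ and its point stabilizers are simply connected and semisimple, so they have Tamagawa number $1$. This gives Siegel's formula in the form due to Weil \cite[Ch.~IV]{We}: for compactly supported $\Phi$,
\[ \int_{\Spin(V)(F)\dom\Spin(V)(\BA_F)}\ \sum_{y\in\mathbf S_\mu(F)}\Phi(g^{-1}y)\,dg=\int_{\mathbf S_\mu(\BA_F)}\Phi . \]

Take for $\Phi$ the characteristic function of $\mathbf S_\mu(F_\infty)\times g_0B\times C$, with $g_0\in G$. The right side does not depend on $g_0$. Let $G^+\subset G$ be the image of $\Spin(W)$, a normal subgroup of finite index. By strong approximation, the left side is the mean of $\Theta_\Omega1_B$ over $\Gamma'\dom G^+g_0$, for a suitable $\Gamma'\subset\Gamma\cap G^+$ of finite index in $\Gamma$. Averaging over the cosets $G^+g_0$ shows that $\Omega\neq\emptyset$, and that $c(\Omega)\vol(B)$ is the stated volume.
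\end{proof}

\section{Limit Multiplicity}
By Theorem \ref{lower}, it remains to study the lattices for which $\rho(\Gamma)$ is bounded below.

\subsection{Level Structures}\label{levels}
Let $w$ be a finite place of $F$, with uniformizer $\varpi_w$. For a quadratic lattice $A$, let $A(\varpi_w)$ be the same module with the form multiplied by $\varpi_w$. Let $H$ be the hyperbolic plane over $\mO_w$, and $N$ the norm form of the unramified quadratic extension. Consider lattices $M\subset V_w$ such that, for some $\alpha\in F_w^\times$,
\begin{equation}\label{shape}
(M,Q/\alpha)\simeq A\perp A'(\varpi_w)\perp\langle\varpi_w^\epsilon u\rangle .
\end{equation}
Here $A$ and $A'$ are orthogonal sums of copies of $H$ and $N$, of ranks $2a$ and $2a'$, while $u$ is a unit and $\epsilon\in\{0,1\}$. Put $b(M)=2a'+\epsilon$.

The lattice
\[ M'=\{x\in M: Q(x)\in\alpha\varpi_w\mO_w,\ (x,M)\subset\alpha\varpi_w\mO_w\} \]
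is stable under $SO(M)$. It satisfies $(M',Q/\alpha\varpi_w)\simeq A'\perp A(\varpi_w)\perp\langle\varpi_w^{1-\epsilon}u\rangle$, so $b(M')=n-b(M)$.

We call $M$ \emph{standard} if it has the form \eqref{shape} with $b(M)\leq m$. Then $a\geq1$, and either $a\geq2$ or $\epsilon=0$. In both cases $(M,Q/\alpha)$ has $H$ as an orthogonal summand, so $M$ represents every element of $\alpha\mO_w$. If $b(M)=0$, then $V_w$ is split and $SO(M)$ is hyperspecial.

\begin{lemma}\label{standard}
\begin{itemize}
\item[(i)] Every bounded subgroup of $SO(V_w)$ stabilizes a standard lattice.
\item[(ii)] Let $w$ be odd and $b(M)=0$. If a subgroup of $SO(M)$ stabilizes a nonzero totally isotropic subspace of $M/\varpi_wM$, then it stabilizes a standard lattice with $b>0$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The subgroup fixes a point of the building. By \cite{BT}, such a point is an additive norm which, in a suitable Witt decomposition with anisotropic kernel $V_0$, has the form
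\[ z+\sum(x_ie_i+y_if_i)\mapsto\min\big(\tfrac12\ord Q(z),\ \ord x_i+c_i,\ \ord y_i-c_i\big),\qquad z\in V_0, \]
with $c_i\in\BR$. The lattice $M$ on which this norm is nonnegative is a sum of copies of $H$ and $H(\varpi_w)$, and of $\{z\in V_0:Q(z)\in\mO_w\}$. As $\dim V_0\in\{1,3\}$, this last lattice is $\langle\varpi_w^\epsilon u\rangle$, $N\perp\langle\varpi_wu\rangle$ or $N(\varpi_w)\perp\langle u\rangle$. So $M$ has the form \eqref{shape}, and $M$ or $M'$ is standard.

(ii) If the subspace has dimension $i$, the preimage in $M$ of its orthogonal complement is $H^{m-i}\perp H(\varpi_w)^i\perp\langle u\rangle$. Here $0<b=2i<n$, and we again pass to $M'$ if necessary.
\end{proof}

For $M$ standard and $\mu\in\mO_w$, let $\sigma_M(\mu)$ be the local density
\[ \sigma_M(\mu)=\lim_{j\to\infty}q_w^{j}\vol\{x\in M:Q(x)/\alpha\equiv\mu \bmod\varpi_w^j\},\qquad\vol(M)=1. \]
Put $\beta(M)=q_w^{-b(M)/2}\sup_\mu\sigma_M(\mu)$.

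\begin{lemma}\label{density}
We always have $\beta(M)\leq1+q_w^{-1}$. If $w$ is odd, then $\beta(M)\leq1+q_w^{-3/2}$. If $b(M)>0$, then $\beta(M)\leq2q_w^{-1/2}$.
\end{lemma}
\begin{proof}
Let $\psi$ be an additive character of $F_w$ with conductor $\mO_w$. Then
\[ \sigma_M(\mu)=1+\sum_{j\geq1}\ \sum_{t\in(\mO_w/\varpi_w^j)^\times}\int_M\psi\big(t\varpi_w^{-j}(Q(x)/\alpha-\mu)\big)\,dx . \]
The integral factors along \eqref{shape}. The first two factors are Gauss sums of absolute value $q_w^{-aj}$ and $q_w^{-a'(j-1)}$, and the third is at most $1$. Since $a+a'=m\geq2$,
\[ \sigma_M(\mu)\leq1+\frac{(1-q_w^{-1})q_w^{1-a}}{1-q_w^{1-m}}\leq1+q_w^{1-a}. \]
If $b\leq1$, then $a=m$ and $\beta(M)\leq q_w^{-b/2}(1+q_w^{-1})$. If $b\geq2$, then $\beta(M)\leq2/q_w$. This gives the first and third claims, and shows that $\beta(M)\leq1$ when $w$ is odd and $b>0$. If $w$ is odd and $b=0$, the third factor has absolute value $q_w^{-j/2}$, and the same sum gives $\beta(M)\leq1+q_w^{1-n/2}$.
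\end{proof}

For any choice of standard lattices $M_w$ at all the finite places, we deduce
\begin{equation}\label{crude}
\prod_w\beta(M_w)\leq\Big(\frac32\,\zeta(3/2)\Big)^d\leq4^d .
\end{equation}
If $b(M_{w_1})>0$ for some $w_1$, the right side can be multiplied by $2q_{w_1}^{-1/2}$.

\subsection{Choice of Test Functions}
We need a totally positive $\mu$ of small norm in a given ideal. We find one by geometry of numbers in a quaternion algebra, as in \cite{KV}. Put
\[ \kappa_d=\frac{((2d+1)!)^{1/2d}}{\pi d}. \]
The AM--GM inequality gives $\kappa_d\leq(d+3/2)/(\pi d)<1$, and Stirling's formula gives $\kappa_d\to2/(\pi e)$.

\begin{lemma}\label{small}
Let $w_0$ be a finite place of $F$. Every fractional ideal $\fa$ contains a totally positive $\mu$ with
\[ \Nm\mu\leq\kappa_d^{\,d}\,q_{w_0}^{1/2}\,D_F\Nm\fa . \]
\end{lemma}
\begin{proof}
Take the totally definite quaternion algebra over $F$ which is unramified at all finite places, except at $w_0$ if $d$ is odd. A maximal order has a fractional right ideal $I$ of reduced norm $\fa$, since the reduced norm is onto at each finite place. As a $\BZ$-lattice with $(x,x)=2\operatorname{Tr}_{F/\BQ}\nrd(x)$, the ideal $I$ has rank $4d$ and Gram determinant at most $D_F^4(\Nm\fa)^4q_{w_0}^2$.

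By Blichfeldt's theorem \cite{Bl}, a Euclidean lattice of even rank $r$ and Gram determinant $\Delta$ has a nonzero vector with $(x,x)\leq\frac2\pi((r/2+1)!)^{2/r}\Delta^{1/r}$. Take $\mu=\nrd(x)$, and use $\operatorname{Tr}\mu\geq d(\Nm\mu)^{1/d}$.
\end{proof}

We write $s!$ for Euler's Gamma function at $s+1$, and put
\[ A_n=\frac{(2\pi)^{n/2}}{\sqrt2\,(n/2-1)!}. \]
Choose $\Gamma$-stable standard lattices $M_w$ for $w\neq v$, and let $M_v=L_0$. Since $\Gamma$ is finitely generated, we can and do require that almost all $M_w$ are completions of one global lattice.

\begin{proposition}\label{volume}
For any finite place $w_0$,
\[ \rho(\Gamma)\leq D_F^{-1/2}\,\big(A_n\kappa_d^{\,n/2-1}\big)^d\,q_{w_0}^{(n-2)/4}\prod_w\beta(M_w). \]
\end{proposition}
\begin{proof}
Let $\alpha_w$ be the scalar attached to $M_w$ in \eqref{shape}, and let $\fa$ be the ideal generated locally by the $\alpha_w$. Take $\mu\in\fa$ as in Lemma \ref{small}. The sets $\mathbf S_\mu(F_w)\cap M_w$ are nonempty. Apply Proposition \ref{prop siegel}, with $B$ the one at $v$ and $C$ the product of the others.

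Let $\Delta$ be the Gram determinant of the $F$-basis of $V$ used to define $dx$. A real place contributes the volume
\[ \frac{(2\pi)^{n/2}\mu^{n/2-1}}{(n/2-1)!}\,|\Delta|^{-1/2}. \]
The Gram determinant of $M_w$ is $2\alpha_w^n\varpi_w^{b(M_w)}$ up to a unit. So a finite place contributes
\[ |2/\Delta|_w^{1/2}\,|\alpha_w|_w^{n/2-1}\,q_w^{-b(M_w)/2}\,\sigma_{M_w}(\mu/\alpha_w). \]
By the product formula,
\[ \rho(\Gamma)\leq D_F^{-(n-1)/2}A_n^d\Big(\frac{\Nm\mu}{\Nm\fa}\Big)^{n/2-1}\prod_w\beta(M_w). \]
Now insert the bound on $\Nm\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Take $w_0\mid2$, so that $q_{w_0}\leq2^d$. Proposition \ref{volume} and \eqref{crude} give
\[ \rho(\Gamma)\leq\left(\frac{2\,(2\sqrt2\,\pi)^{n/2}}{(n/2-1)!}\right)^d. \]
For $n=53$ the quantity in parentheses is less than $0.36$. Passing from $n$ to $n+2$ multiplies it by $4\sqrt2\pi/n$, which is less than $1$ in this range. So $\rho(\Gamma)<1$, and Theorem \ref{lower} applies with $i=0$.
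\end{proof}

\subsection{Maximal Lattices}\label{maximal}
We use the unconditional discriminant bound of Odlyzko and Poitou with the terms for the finite places retained \cite{Po}; see also \cite[\S3]{TV}. It implies that for fixed $Y$ and totally real $F$ of degree $d\to\infty$,
\begin{equation}\label{odlyzko}
\tfrac12\log D_F\geq\big(\tfrac12\log(4\pi e^{1+\gamma_0})-o(1)\big)d+\sum_{q_w\leq Y}\frac{2\log q_w}{q_w+1}.
\end{equation}
Here $\gamma_0$ is Euler's constant, and $(4\pi e^{1+\gamma_0})^{1/2}>7.7$.

\begin{proposition}\label{prop maximal}
Let $\varepsilon>0$. There is $Y_\varepsilon$ such that, if $\rho(\Gamma)\geq\varepsilon$, then $d$ and $D_F$ are at most $Y_\varepsilon$, and $\Gamma$ stabilizes no standard lattice with $b>0$ at any place with $q_w>Y_\varepsilon$. Up to conjugacy, every such $\Gamma$ is contained in one of finitely many lattices $\Gamma_K$.
\end{proposition}
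\begin{proof}
Apply Proposition \ref{volume} with $w_0=v$. We first bound $d$. There are at most $d$ places with any given norm, and at most $d$ dyadic places. So by Lemma \ref{density} there is an absolute constant $Y$ with $\sum_{q_w>Y}\log\beta(M_w)\leq d/10$. At the remaining places we use
\[ \log\beta(M_w)\leq\log(1+q_w^{-1})\leq\frac{2\log q_w}{q_w+1}, \]
so their contribution is absorbed by the sum in \eqref{odlyzko}. Next,
\[ \lim_{d\to\infty}A_n\kappa_d^{\,n/2-1}=\frac{\pi e}{2\sqrt2}\cdot\frac{(4/e)^{n/2}}{(n/2-1)!}. \]
This decreases with the odd integer $n\geq5$, and equals $5.96\ldots$ for $n=5$. Therefore
\[ \frac1d\log\rho(\Gamma)\leq\log6-\log7.7+\frac1{10}+o(1)\qquad(d\to\infty). \]
The constant on the right is negative, so $d$ is bounded.

With $d$ bounded, Proposition \ref{volume} and \eqref{crude} give $\rho(\Gamma)\ll D_F^{-1/2}$. If $\Gamma$ stabilizes a standard lattice with $b>0$ at $w_1$, we can take it as $M_{w_1}$, and get $\rho(\Gamma)\ll q_{w_1}^{-1/2}$. This proves the first statement.

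By Hermite's theorem there are finitely many pairs $(F,v)$. The space $V$ is split at all places with $q_w>Y_\varepsilon$, so there are finitely many $V$ up to similarity. The group $\Gamma$ lies in $\Gamma_K$ for a maximal compact subgroup $K=\prod K_w$ which is hyperspecial when $q_w>Y_\varepsilon$. Hyperspecial subgroups of the adjoint group $SO(V_w)$ are all conjugate, and each $SO(V_w)$ has finitely many classes of maximal compact subgroups. So these $K$ form finitely many classes under $SO(V)(\Av)$. By finiteness of class numbers, they form finitely many classes under $SO(V)(F)$. Finally, $k$ has finitely many automorphisms, so there are finitely many identifications of $SO(V_v)$ with $G$ up to conjugacy.
\end{proof}

\subsection{Subgroups of Finite Index}\label{subgroups}
From now on in this section, $n\neq7$. This is needed for the following lemma.

\begin{lemma}\label{transitive}
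Let $\mathsf k$ be a field of characteristic zero and $\mathsf F$ an \'etale $\mathsf k$-algebra. Let $\mathsf V$ be a nondegenerate quadratic $\mathsf F$-module of rank $n$, and let $\mu\in\mathsf F^\times$. Let $R\subsetneq\Res_{\mathsf F/\mathsf k}SO(\mathsf V)$ be an algebraic $\mathsf k$-subgroup which has a dense orbit on $\Res_{\mathsf F/\mathsf k}\{Q=\mu\}$. Then $R$ stabilizes a nonzero totally isotropic $\mathsf F$-submodule of $\mathsf V$.
\end{lemma}
\begin{proof}
If $R$ has a nontrivial unipotent radical, then by Borel--Tits \cite{BoT} it lies in a proper parabolic $\mathsf k$-subgroup, and we are done. Suppose instead that $R^0$ is reductive.

We may extend scalars to $\BC$ from a finitely generated field of definition. Then $R^0\subsetneq SO_n(\BC)^r$ has a dense orbit on a product of $r$ complex spheres, so its invariant regular functions there are constant. After conjugation, $R^0$ has a Zariski dense compact connected subgroup $R_c\subset SO_n(\BR)^r$. Invariant polynomials separate the orbits of $R_c$, so $R_c$ is transitive on $(S^{2m})^r$.

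By Montgomery--Samelson and Borel \cite{MS,Bo}, a closed connected subgroup of $SO_{2m+1}(\BR)$ which is transitive on $S^{2m}$ is the whole group, or is $G_2$ with $m=3$. So $R_c$ maps onto each factor. The group $SO_n(\BR)$ is simple and has only inner automorphisms. As $R_c$ is proper, its projection to some pair of factors is then the graph of conjugation by an element $g$. The function $(gx_i,x_j)$ is a nonconstant invariant, which is a contradiction.
\end{proof}

Fix $F,v,V$ and $K=\prod K_w$, and fix $\varepsilon>0$. Let $\Gamma$ range over the finite index subgroups of $\Gamma_K$ with $\rho(\Gamma)\geq\varepsilon$. All constants below may depend on these fixed data, but not on $\Gamma$.

Let $\tilde K=\prod_\ell\tilde K_\ell$ be the preimage of $K$ in $\Spin(V)(\Av)$, where we group the places by the rational prime $\ell$ below them. Let $\tilde\Gamma$ be the preimage of $\Gamma$ in $\Spin(V)(F)$. Its closure $U\subset\tilde K$ is open, by strong approximation.

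The spinor norm takes finitely many values on the finitely generated group $\Gamma_K$. So the image of $\tilde\Gamma$ has bounded index in $\Gamma$. By \eqref{index} we may decrease $\varepsilon$ and assume that $\Gamma$ equals this image. Since the congruence kernel is finite, $[\Gamma_K:\Gamma]\ll[\tilde K:U]$. Our goal is to bound this last index.

Proposition \ref{prop siegel} with $C=Ux$ shows that for each totally positive $\mu$ there is $c_\mu>0$ with
\begin{equation}\label{orbits}
\vol(Ux)\geq c_\mu\qquad\text{for all }x\in\mathbf S_\mu(\Av).
\end{equation}
Fix a global lattice in $V$. For $\ell$ large it defines a semisimple group scheme $\mG$ over $\BZ_\ell$, the restriction of scalars of $\Spin(V)$, with $\tilde K_\ell=\mG(\BZ_\ell)$. Let $\fg$ be its Lie algebra.

\begin{lemma}\label{mod l}
For $\ell$ large, $U$ maps onto $\mG(\BF_\ell)$.
\end{lemma}
\begin{proof}
Suppose not, for a sequence of lattices and of primes $\ell\to\infty$. Let $\Delta_\ell\subsetneq\mG(\BF_\ell)$ be the image. Apply \eqref{orbits} with $\mu=1$, to points in a fixed $\tilde K$-stable compact open set. This gives $c>0$ such that every orbit of $\Delta_\ell$ on $\mathbf S_1(\mO_F/\ell)$ has at least $c\,\ell^{d(n-1)}$ elements.

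Fix an embedding of $\mG$ in a general linear group. Let $\fl_\ell\subset\fg(\BF_\ell)$ be the span of the logarithms of the elements of order $\ell$ in $\Delta_\ell$. By Nori's theorem \cite[Theorem B]{No}, for $\ell$ large $\fl_\ell$ is the Lie algebra of a connected algebraic subgroup whose $\BF_\ell$-points of order $\ell$ all lie in $\Delta_\ell$. As $\mG(\BF_\ell)$ is generated by elements of order $\ell$, we have $\fl_\ell\neq\fg(\BF_\ell)$.

Suppose that $\fl_\ell$ is an ideal. Then it projects to zero in the factor of some $w\mid\ell$, so the image of $\Delta_\ell$ in $SO_n(\BF_w)$ has order prime to $\ell$. By Jordan's theorem this image has an abelian subgroup of bounded index. Decomposing $\BF_w^n$ shows that an abelian subgroup of order prime to $\ell$ has at most $2^n(q_w+1)^m$ elements. But the orbits on $\mathbf S_1(\BF_w)$ have $\gg q_w^{2m}$ elements. This is impossible for large $\ell$.

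So $\fl_\ell$ is not an ideal. Let $R_\ell$ be its stabilizer in $\Res SO(V)$ over $\BF_\ell$; it contains the image of $\Delta_\ell$. The orbits of the groups $R_\ell$ belong to one constructible family, indexed by a subspace of $\fg$ and a point of the quadric. So an orbit of dimension $j$ has $O(\ell^j)$ rational points. Hence $R_\ell$ has a dense orbit on $\Res\mathbf S_1$ for large $\ell$.

Now let $\mathsf k$ be a nonprincipal ultraproduct of the fields $\BF_\ell$, and $\mathsf F=F\otimes_\BQ\mathsf k$. The ultraproduct of the $\fl_\ell$ is not an ideal, so its stabilizer $R$ is a proper subgroup. It has a dense orbit, and Lemma \ref{transitive} applies. By \L o\'s's theorem, for infinitely many $\ell$ the group $\Delta_\ell$ stabilizes a nonzero totally isotropic subspace modulo some $w\mid\ell$. By Lemma \ref{standard}(ii), this contradicts Proposition \ref{prop maximal}.
\end{proof}

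\begin{lemma}\label{large primes}
There is $\ell_1$ such that $U\supset\prod_{\ell>\ell_1}\tilde K_\ell$.
\end{lemma}
\begin{proof}
For $\ell$ large, a closed subgroup of $\mG(\BZ_\ell)$ which maps onto $\mG(\BF_\ell)$ is the whole group \cite{Va}. So there is $\ell_0$ such that $U$ projects onto $\tilde K_\ell$ for $\ell>\ell_0$. For these $\ell$, the simple quotients and the nonabelian composition factors of $\tilde K_\ell$ are the groups $\Omega_n(\BF_w)$ with $w\mid\ell$. Choose $\ell_1\geq\ell_0$ larger than the order of every finite simple section of $\tilde K_\ell$ for $\ell\leq\ell_0$.

Let $\ell>\ell_1$. By Goursat's lemma, $\tilde K_\ell/(U\cap\tilde K_\ell)$ is a quotient of the projection of $U$ to $\prod_{\ell'\neq\ell}\tilde K_{\ell'}$. Each composition factor of this projection is a composition factor of the projection of $U$ to a single $\tilde K_{\ell'}$. None of them is $\Omega_n(\BF_w)$ with $w\mid\ell$. Hence $U\supset\tilde K_\ell$, and we conclude because $U$ is closed.
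\end{proof}

\begin{proposition}\label{prop subgroups}
The index $[\tilde K:U]$ is bounded.
\end{proposition}
\begin{proof}
By Lemma \ref{large primes}, we can view $U$ as a subgroup of $P=\prod_{\ell\leq\ell_1}\tilde K_\ell$. After changing $c_\mu$, the bound \eqref{orbits} holds for its orbits on the product of the spheres at the corresponding places.

Suppose that $[P:U_i]\to\infty$. Passing to a subsequence, $U_i$ converges to a closed subgroup $U_\infty$. This means that for every open normal $P'\subset P$, we have $U_iP'=U_\infty P'$ for large $i$. Letting $P'$ shrink shows that $U_\infty$ also satisfies \eqref{orbits}.

The group $U_\infty$ is not open. If it were, its Frattini subgroup would be open, since $U_\infty$ would be virtually a finite product of finitely generated pro-$\ell$ groups. Taking $P'$ inside this Frattini subgroup would give $U_i=U_\infty$ for large $i$.

An open subgroup of $P$ is a product of pro-$\ell$ groups for distinct $\ell$, and its closed subgroups are products too. So for some $\ell$, the projection of $U_\infty$ to $\tilde K_\ell$ has a Lie algebra $\fu$ which is a proper $\BQ_\ell$-subalgebra of $\bigoplus_w\mathfrak{so}(V_w)$. Here $w$ runs over the places above $\ell$ other than $v$. The orbits of this projection on $\prod_w\mathbf S_\mu(F_w)$ have positive measure, so they are open.

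In particular $\fu$ is not an ideal, since a proper ideal kills one of the factors. The stabilizer $R$ of $\fu$ is therefore a proper algebraic subgroup. It contains the image of $U_\infty$, so it has a dense orbit. By Lemma \ref{transitive}, $U_\infty$ stabilizes a nonzero totally isotropic subspace $I\subset V_w$ for some $w$.

As $n$ is odd, $I^\perp$ contains a vector $x_w$ with $Q(x_w)\neq0$. By weak approximation we can rescale it so that $Q(x_w)=\mu$ for a totally positive $\mu\in F$. The orbit of $x_w$ lies in $I^\perp\cap\mathbf S_\mu(F_w)$, which has measure zero. This contradicts \eqref{orbits}.
\end{proof}

A finitely generated group has finitely many subgroups of each index. Together, Propositions \ref{prop maximal} and \ref{prop subgroups} give the following.

\begin{theorem}\label{rho}
Let $m\neq3$ and $\varepsilon>0$. There are finitely many conjugacy classes of lattices $\Gamma\subset G$ with $\rho(\Gamma)\geq\varepsilon$.
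\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}(i) and (ii)]
We may assume that $M$ is an integer. If $\ex(\Gamma)\leq M$, then $\rho(\Gamma)\geq(1+\deg T)^{-M}$ by Theorem \ref{lower}. Part (i) follows from Proposition \ref{prop maximal}, and part (ii) from Theorem \ref{rho}.
\end{proof}

\section{Applications to the Spectral Gap.}\label{applications}

\subsection{The Lower Bound}
The argument uses the square root device of Herz \cite{He}.

\begin{proof}[Proof of Theorem \ref{gap}(i)]
By Theorem \ref{rho} we have $\rho(\Gamma_i)\to0$. Choose $\Omega_i,B_i\subset S_{\mu_i}$ with $c(\Omega_i)\vol(B_i)\to0$. After scaling by $k^\times$, the $\mu_i$ lie in a finite set, so it is enough to treat the case where they all equal one $\mu$. The volumes of the nonempty shells of $S_\mu$ are bounded below: for large $j$, each is $q^{n-2}$ times the previous one. Hence $c(\Omega_i)\to0$.

Consider the self-adjoint operator $T$ on $L^2(S_\mu)^{K_0}$, in the orthonormal basis given by the shells. By \eqref{shift} and \eqref{jacobi}, for large $j$ its matrix is tridiagonal, with diagonal entries $q+\dots+q^{2m-2}$ and off-diagonal entries $q^{m-1/2}$. Given $\eta>0$, the sum $\phi\geq0$ of enough consecutive basis vectors therefore satisfies $\ip{T\phi}{\phi}\geq(\lambda_\infty-\eta)\|\phi\|^2$.

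Let $f_i=(\Theta_{\Omega_i}(\phi^2))^{1/2}$. Then $\|f_i\|^2=c(\Omega_i)\|\phi\|^2$. By Cauchy--Schwarz,
\[ f_i(g)f_i(gh)\geq\sum_{y\in\Omega_i}\phi(g^{-1}y)\,\phi(h^{-1}g^{-1}y). \]
Integrating over $g$ and over $h\in K_0\delta K_0$ gives
\[ \ip{Tf_i}{f_i}\geq c(\Omega_i)\ip{T\phi}{\phi}\geq(\lambda_\infty-\eta)\|f_i\|^2 . \]
The support of $f_i$ has measure at most $c(\Omega_i)\vol(\operatorname{supp}\phi)$, which tends to $0$. So the projection of $f_i/\|f_i\|$ to the constants tends to $0$. We conclude that $\liminf\lambda(\Gamma_i)\geq\lambda_\infty-\eta$.
\end{proof}

\subsection{The Upper Bound}\label{upper}
Let $\pi$ be an automorphic representation of $SO(V)$ which is trivial at infinity and spherical at $v$. By \cite{A,Sh}, it has a parameter
\[ \psi=\boxplus_i\,(\sigma_i\boxtimes\nu(r_i)),\qquad\sum_i n_ir_i=2m, \]
where $\sigma_i$ is a self-dual cuspidal representation of $GL_{n_i}(\BA_F)$. The Satake parameter of $\pi_v$ is that of $\psi_v$. At each real place the infinitesimal character of $\psi$ is $\{\pm\frac12,\dots,\pm\frac{2m-1}2\}$. In particular each $\sigma_i$ is regular algebraic up to a twist, so it is tempered at $v$ by \cite{Cl}.

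\begin{proof}[Proof of Theorem \ref{gap}(ii)]
If $\Gamma\supset\Gamma_K$, every eigenvalue of $T$ on $\Gamma\dom G/K_0$ comes from some $\pi$ as above. Put $[r]=(q^{r/2}-q^{-r/2})/(q^{1/2}-q^{-1/2})$. By temperedness of the $\sigma_{i,v}$, the eigenvalue has absolute value at most
\[ q^{m-1/2}\sum_i n_i[r_i], \]
while $\lambda_\infty=q^{m-1/2}([2m-2]+2)$.

We now use the archimedean places. If $n_i=1$, then $\sigma_i$ is a quadratic character. So $r_i$ is even, and this summand contributes $\pm\frac12$ to the infinitesimal character. There is thus at most one $i$ with $n_i=1$. For all the others, $r_i\leq m\leq2m-4$. Let $r=\max r_i$. There are three cases.
\begin{itemize}
\item[-] If $r=2m$, the eigenvalue is $\pm\deg T$. The eigenvalue $\deg T$ occurs only for the constants, because $K_0$ and $\delta$ generate $G$.
\item[-] If $r=2m-2$, the rest of $\psi$ is a cuspidal representation of $GL_2$. The bound is then exactly $\lambda_\infty$.
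\item[-] If $r\leq2m-4$, then $\sum n_i[r_i]\leq[2m-4]+[4]$, since $r\mapsto[r]$ is convex and $[0]=0$.
\end{itemize}
In the last case put $s(j)=q^{j/2}+q^{-j/2}$, which is convex and increasing for $j\geq0$. As $m\geq4$,
\[ [2m-2]+2-[2m-4]-[4]=\big(s(2m-3)-s(3)\big)-\big(s(1)-s(0)\big)\geq0 . \]
Hence $\lambda(\Gamma)\leq\lambda_\infty$.
\end{proof}

\end{document}
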